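# Many Unentangled Quantum Witnesses with a Small Gap Can Be Simulated in Subexponential Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** An existential sentence over quantum states asks whether $k$ unentangled witnesses of dimension $d$ can make a given measurement accept. We prove that for every $\varepsilon>0$ there is $\beta>0$ such that the best acceptance probability can be computed deterministically, within additive error $\delta$, in time $\exp(d^{\varepsilon})$ whenever $k/\delta\le d^{\beta}$. The best published bound, already for two witnesses and constant error, is $\exp(\tilde O(\sqrt d))$. Consequently, $n^{o(1)}$ witnesses of logarithmic length with gap $n^{-o(1)}$ cannot verify NP unless NP has subexponential quantum algorithms. This is sharp, since a polynomial number of witnesses or a polynomially small gap is known to suffice. The algorithm also handles one further universal quantifier. The proof shows that some nearly optimal witness has a description of only $d^\varepsilon$ bits.

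**Key words:** quantum quantifier, unentangled witness, QMA(k), best separable state, descriptional complexity, recovery map

## 1 Background, Motivation, and the Main Results

Yamakami [Yam20] characterized quantum polynomial time by a small set of function schemata. Among the intended uses of this characterization were a notion of descriptional complexity and a first-order theory whose bounded quantifiers range over quantum states, continuing [Yam02]. A basic question about such a theory is how hard its sentences are to decide.

This question is difficult already for existential sentences. A schematic function followed by a measurement defines an operator $0\preceq M\preceq I$. A sentence with $k$ existential quantifiers over $\mathbb C^d$ then asks for the value
$$h_k(M)=\max_{\|a_1\|=\dots=\|a_k\|=1}\langle a_1\otimes\dots\otimes a_k|M|a_1\otimes\dots\otimes a_k\rangle .$$
The corresponding class $\mathrm{QMA}(k)$ was introduced by Kobayashi, Matsumoto, and Yamakami [KMY03]. Approximating $h_2$ is the *best separable state* problem.

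Such quantifiers are powerful. Blier and Tapp [BT12] verified NP with two witnesses of $O(\log n)$ qubits and a gap of $1/\mathrm{poly}(n)$. Aaronson, Beigi, Drucker, Fefferman, and Shor [ABD+09] obtained a constant gap with $\tilde O(\sqrt n)$ such witnesses. Both protocols pay a power of $n$, either in the gap or in the number of witnesses. It is natural to ask whether this price is necessary.

Known algorithms do not answer this question. Quasi-polynomial or better bounds hold for one-way LOCC measurements [BCY11, BH13] and for operators of bounded Frobenius norm [Mal26]. For general $M$, Barak, Kothari, and Steurer [BKS17] achieved time $\exp(\tilde O(\sqrt d))$ for two witnesses and perfect completeness; see also [AHR26]. Jeronimo, Wu, and Xu [JWX26] removed the completeness assumption and obtained time $\exp(\tilde O(\sqrt d/\delta))$. These bounds are compatible with NP-hardness at constant error. In the other direction, the Exponential Time Hypothesis (ETH) excludes polynomial time [HM13].

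We show that the price is necessary. Our main theorem (Theorem 4.1) maximizes $\langle y^{\otimes k}|G|y^{\otimes k}\rangle$ over unit vectors, for any Hermitian $G$ with $\|G\|\le1$. It achieves error $\delta$ in time $\exp(d^\varepsilon)$ as long as $k/\delta\le d^{\beta(\varepsilon)}$. It has three consequences.

1) The same time bound holds for $h_k(M)$ (Corollary 4.5). In particular, best separable state with error $d^{-o(1)}$ is not NP-hard under ETH.

2) Verifying NP with logarithmic witnesses requires $k/\delta$ to be polynomially large, unless NP has subexponential quantum algorithms (Corollary 4.6).

3) The bound extends to one universal quantifier placed after the existential ones. This covers the third level of the quantum polynomial hierarchy of [GSS+22].

We do not prove $\mathrm{QMA}(2)\subseteq\mathrm{EXP}$. For witnesses of $q$ qubits, our time bound is $2^{2^{o(q)}}$.

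The algorithm enumerates short descriptions of witnesses. Fix an optimal witness $x$, which the algorithm does not see. The analysis uses two mechanisms.

- Suppose that a bounded test varies at first order along directions in which the objective is flat at $x$. Then we perturb the objective by this test, and an entropy potential increases. This can happen only a limited number of times.
- Suppose that a subspace attached to $x$ by a polynomial hardly moves along the flat directions. Then a quantum recovery map can copy it, which forces it to have a short description. This is our key lemma.

To connect the two, we start from the line spanned by $x$ and repeatedly adjoin derivatives along flat directions. Each step either multiplies the dimension by a power of $d$ or allows the key lemma to apply. If the dimension fills the ambient space, we obtain a test of the first kind.

Several tools are borrowed. We learn states by matrix multiplicative weights [TRW05, ACH+18]. We use the chain rule for conditional mutual information as in [BCY11, BH13], and the recovery theorem of [FR15, JRS+18]. Recovery maps were related to cloning in [LW17]. The Lipschitz observables in Section 5.2 come from [DMTL21], and the pinching there comes from [Hay02]. The universal quantifier is removed by the method of [Aar06, HLM17].

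Section 2 fixes notation, and Section 3 develops a calculus of polynomials. Section 4 derives the main theorem from the key lemma, whose proof is postponed to Section 5. Section 6 discusses open problems.

## 2 Fundamental Notions and Notation

### 2.1 Matrices and Entropies

Let $V=\mathbb C^d$, and write $y^k$ for $y^{\otimes k}$. We denote a subspace and its orthogonal projector by the same letter, so that $L^\perp=I-L$. The operator, Hilbert–Schmidt, and trace norms are $\|\cdot\|$, $\|\cdot\|_2$, and $\|\cdot\|_1$. Spectral projectors are written $\{Z\ge a\}$. An *effect* is an operator between $0$ and $I$.

We write $\mathrm{rk}_\tau(Z)$ for the number of singular values of $Z$ larger than $\tau$. By Weyl's inequalities,
$$\mathrm{rk}_{\tau+\tau'}(Z+Z')\le \mathrm{rk}_\tau Z+\mathrm{rk}_{\tau'}Z'.$$

Logarithms are natural, $S$ is von Neumann entropy, and $I(A:B|E)=S(A|E)-S(A|EB)$. We freely use the following standard facts:

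- the Golden–Thompson inequality and operator monotonicity of the logarithm;
- $|S(A|E)|\le\log\dim A$ and $\rho_{AE}\preceq(\dim A)\,I\otimes\rho_E$;
- $\|\rho-\Pi\rho\Pi\|_1\le2\sqrt{1-\mathrm{tr}\,\Pi\rho}$ for a projector $\Pi$;
- a $c$-Lipschitz function on the unit sphere of $\mathbb C^R$ has variance at most $c^2/R$.

**Fact 2.1** ([JRS+18]). *For a positive definite state $\omega_{EB}$, define the channel*
$$\mathcal R(Z)=\int_{\mathbb R}\frac{\pi/2}{\cosh\pi u+1}\,C_u(Z\otimes I_B)C_u^\dagger\,du,\qquad C_u=\omega_{EB}^{(1+iu)/2}\omega_E^{-(1+iu)/2}.$$
*Then $\mathcal R(\omega_E)=\omega_{EB}$. For every extension $\omega_{AEB}$, the fidelity $\|\sqrt{\omega_{AEB}}\sqrt{\mathcal R(\omega_{AE})}\|_1$ is at least $e^{-I(A:B|E)/2}$.*

**Fact 2.2** (matrix Khintchine inequality; see [Tro16]). *For Hermitian operators $Z_a$ on $\mathcal E$ and independent uniform signs $\chi_a$,*
$$\mathbb E\,\mathrm{tr}\Big(\sum_a\chi_aZ_a\Big)^{2p}\le(2p)^p(\dim\mathcal E)\Big\|\sum_aZ_a^2\Big\|^p.$$

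The left side is unchanged if the signs are only $2p$-wise independent. One can generate $n$ such signs from $O(p\log n)$ bits [ABI86].

### 2.2 Parameters and Described Objects

Fix $\varepsilon\in(0,1/20]$, and put
$$N=\lceil d^{\varepsilon}\rceil,\qquad K=\lceil d^{\varepsilon^2}\rceil,\qquad b=(k/\delta)\log d .$$
A positive quantity is *moderate* if it lies between $b^{-C}$ and $b^C$ for a constant $C$ depending only on $\varepsilon$. Finitely many such constants will occur. We take $\beta$ so small and $d$ so large that every moderate quantity that occurs is at most $d^{\varepsilon^4}$. Bounded $d$ is handled by exhaustive search.

The notation $o(\cdot)$ refers to $d\to\infty$ with $\varepsilon$ fixed. **Constants in $O(\cdot)$ are absolute** and do not depend on $\varepsilon$.

A nondeterministic procedure is *short* if it guesses $N^{O(1)}$ bits and runs in time $\exp(N^{O(1)})$. We say that there is a *described* object with some property if a fixed short procedure, given the matrices described so far, outputs such an object on some sequence of guesses. The correct guesses may depend on a vector $x$ that the procedure never sees. A sequence of $N^{O(1)}$ short procedures is again short.

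We present the procedures in exact arithmetic. All logarithms and negative powers are taken of matrices whose least eigenvalue is at least $\exp(-N^{O(1)})$. Every spectral threshold, including the one used to compute a span, can be shifted by a negligible guessed amount so that it stays $\exp(-N^{O(1)})$ away from the spectrum. Hence finite precision suffices within the same time bound.

## 3 A Calculus of Polynomials on Quantum States

### 3.1 Definition and Basic Properties

**Definition 3.1.** A *polynomial from $H_1$ to $H_2$* is a function of a unit vector $y\in V$ of the form
$$F(y)=(I\otimes\langle y^{a}|)\,\hat F\,(I\otimes|y^{a'}\rangle),\qquad \hat F:H_1\otimes V^{\otimes a'}\to H_2\otimes V^{\otimes a}.$$
It is given by its *presentation* $\hat F$. The copies of $V$ are its *slots*, and its *size* is $\max\{a,a',\|\hat F\|\}$. It is *balanced* if $a=a'$. It is *Hermitian* if, in addition, all its values are Hermitian; in that case we take $\hat F$ Hermitian.

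We may add slots on which $\hat F$ acts trivially, and we may symmetrize $\hat F$ over its slots. The swap operator presents $yy^\dagger$, so $Q_y=I-yy^\dagger$ is also a polynomial. Products and adjoints of polynomials are polynomials. So are sums whose terms have the same value of $a-a'$.

The *derivative* $\partial F(y):H_1\otimes V\to H_2$ is obtained by replacing one ket $y$ by $Q_y\varphi$, where $\varphi$ is the new argument, and summing over the $a'$ kets. For $\varphi\perp y$, it is the complex-linear part of the first-order change of $F$ under $y\mapsto y+\varphi$. It is again a polynomial, it satisfies $\|\partial F(y)\|\le a'\|\hat F\|$, and
$$\partial(F_1F_2)=\partial F_1\,(F_2\otimes I)+F_1\,\partial F_2 .$$
Each of these operations increases size at most polynomially.

For balanced $F$ with $a$ slots, let $\hat F_n$ be the average of $\hat F$ over all ordered $a$-tuples of distinct slots among $n$ slots.

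**Lemma 3.2.** *For every unit vector $u$, we have $\|(\hat F_n-F(y)\otimes I)(u\otimes y^n)\|\le a\|\hat F\|/\sqrt n$.*

**Proof.** Each tuple contributes a vector of norm at most $\|\hat F\|$. This vector is orthogonal to $H_2\otimes y^n$ and equals $y$ in all slots outside the tuple. Hence disjoint tuples contribute orthogonal vectors. Two random tuples intersect with probability at most $a^2/n$. $\square$

### 3.2 Flat Directions

Let $g$ be a scalar Hermitian polynomial with $a$ slots and symmetric presentation $\hat g$. Put $v_g=-(\partial g)^\dagger$ and $A_g=\partial v_g$. Direct differentiation gives
$$A_g(y)=Q_y\big(a\,g(y)I-a^2\langle y^{a-1}|\hat g|y^{a-1}\rangle\big)Q_y ,$$
so $A_g$ is Hermitian. For $\varphi\perp y$ with $\|\varphi\|\le1/a$, we have
$$g\Big(\frac{y+\varphi}{\|y+\varphi\|}\Big)=g(y)-2\,\mathrm{Re}\langle v_g(y)|\varphi\rangle-\langle\varphi|A_g(y)|\varphi\rangle+\mathrm{Re}\,B(\varphi,\varphi)+O(a^3\|\hat g\|\|\varphi\|^3),$$
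where $B$ is a complex bilinear form.

At a maximizer $x$ of $g$ we have $v_g(x)=0$. Comparing $\varphi$ with $i\varphi$ also gives $|\mathrm{Re}\,B(\varphi,\varphi)|\le\langle\varphi|A_g(x)|\varphi\rangle$. Hence
$$g\Big(\frac{x+\varphi}{\|x+\varphi\|}\Big)\ge g(x)-2\langle\varphi|A_g(x)|\varphi\rangle-O(a^3\|\hat g\|\|\varphi\|^3).\tag{1}$$

The next lemma provides a polynomial that selects the directions in which $A_g$ is small.

**Lemma 3.3.** *Let $g$ have moderate size, and let $\kappa\le1$ be moderate. One can compute a balanced polynomial $q$ of moderate size such that $P=I-qA_g$ satisfies $\|P(y)\|\le2$ and $\|A_g(y)P(y)\|\le2\kappa$ for all $y$.*

**Proof.** Let $s\ge1$ bound the size of $A=A_g$. Put
$$m=\lceil s^2/\kappa^2\rceil,\qquad h(t)=(1-t^2/s^2)^m,\qquad q_0(t)=\frac{1-h(t)}t=\frac t{s^2}\sum_{i<m}(1-t^2/s^2)^i .$$
On $[-s,s]$ we have $0\le h\le1$ and $|t\,h(t)|\le\kappa$.

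Let $q$ be presented by $q_0(\hat A_n)$, whose norm is at most $m/s$. Apply Lemma 3.2 factor by factor in each of the $m$ products. For a moderate $n$, this gives $\|q(y)-q_0(A(y))\|\le\kappa/s^2$. Thus $\|P(y)-h(A(y))\|\le\kappa/s$, and both claims follow. $\square$

### 3.3 Learning by Guessing

A *test* is a Hermitian operator of norm at most $1$. For a state $\sigma$, a test $T$, and $0<\gamma\le1$, let $\sigma[\gamma T]$ be the state proportional to $\exp(\log\sigma+\gamma T)$. The Golden–Thompson inequality gives
$$\log\sigma[\gamma T]\succeq\log\sigma+\gamma(T-\mathrm{tr}\,\sigma T)-\gamma^2.\tag{2}$$

Throughout this subsection, $\xi$ is an unknown state on a space $\mathcal E$ with $1\le\log\dim\mathcal E\le N^{O(1)}$.

**Lemma 3.4.** *Let $N^{-O(1)}\le\alpha\le1$. Suppose that a short procedure, given a state $\sigma$, outputs a test on each sequence of guesses. Then there is a described $\sigma$ such that every test $T$ produced from $\sigma$ satisfies $|\mathrm{tr}\,T(\sigma-\xi)|\le\alpha$.*

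**Proof.** Start from the maximally mixed state. While some test violates the bound, guess it together with a sign, and replace $\sigma$ by $\sigma[\pm\frac\alpha2T]$. By (2), the relative entropy $\mathrm{tr}\,\xi(\log\xi-\log\sigma)$ drops by at least $\alpha^2/4$. It starts at no more than $\log\dim\mathcal E$ and is never negative. $\square$

For a Hermitian operator $\hat F$ on $\mathcal X\otimes\mathcal E$, choose an orthonormal basis $(E_a)$ of the Hermitian operators on $\mathcal X$. Put $Z_a=\mathrm{tr}_{\mathcal X}[(E_a\otimes I)\hat F]$, so that $\sum_aZ_a^2=\mathrm{tr}_{\mathcal X}\hat F^2$. We always have $\dim\mathcal X\le d^2$.

**Lemma 3.5.** *Suppose that $\|\mathrm{tr}_{\mathcal X}\hat F^2\|\le D$. There is a short procedure producing tests on $\mathcal E$ with the following property. For every real-linear map $\Phi$ into a Hilbert space, one of its tests $T$ satisfies*
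$$\|\Phi(T)\|^2\ge\frac{\sum_a\|\Phi(Z_a)\|^2}{1200\,D\log\dim\mathcal E}.$$

**Proof.** Put $p=\lceil2\log\dim\mathcal E\rceil$, and guess the seed of $2p$-wise independent signs $\chi_a$. Let $Z=\sum\chi_aZ_a$. Output $Z/\sqrt{600D\log\dim\mathcal E}$ if this is a test, and output $0$ otherwise.

By Fact 2.2 and Markov's inequality, the second case has probability at most $1/100$. Also $\mathbb E\|\Phi(Z)\|^4\le3(\mathbb E\|\Phi(Z)\|^2)^2$. By the Paley–Zygmund inequality, $\|\Phi(Z)\|^2\ge\frac12\sum\|\Phi(Z_a)\|^2$ with probability at least $1/12$. Some seed therefore satisfies both conditions. $\square$

**Lemma 3.6.** *Suppose that $\|\mathrm{tr}_{\mathcal X}\hat F^2\|\le D$ and $\alpha\ge N^{-O(1)}$. Write $F[\sigma]=\mathrm{tr}_{\mathcal E}[\hat F(I\otimes\sigma)]$. There is a described state $\sigma$ with $\|F[\sigma]-F[\xi]\|_2^2\le\alpha D$.*

**Proof.** Apply Lemma 3.4 to the tests of Lemma 3.5, with precision $(\alpha/(1200\log\dim\mathcal E))^{1/2}$. For $\Phi(T)=\mathrm{tr}\,T(\sigma-\xi)$, we have $\sum_a\Phi(Z_a)^2=\|F[\sigma]-F[\xi]\|_2^2$. $\square$

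## 4 Main Contributions

### 4.1 Short Descriptions of Optimal Witnesses

**Theorem 4.1 (Main Theorem).** *For every $\varepsilon>0$ there are $\beta>0$ and a deterministic algorithm with the following property. Let $G$ be Hermitian on $V^{\otimes k}$ with $\|G\|\le1$, let $0<\delta\le1$, and suppose that $k/\delta\le d^\beta$. In time $\exp(d^\varepsilon)$, up to a polynomial factor in the input length, the algorithm finds a unit vector $z$ with*
$$\langle z^k|G|z^k\rangle\ge\max_{\|y\|=1}\langle y^k|G|y^k\rangle-\delta .$$

We will show that such a $z$ is described. Trying all guesses and keeping the best output takes time $\exp(N^{O(1)})$. Since the exponent is absolute, rescaling $\varepsilon$ then gives the theorem.

The proof rests on the following lemma. Informally, it says that if the range of a polynomial and the range of its derivative both lie in a small subspace, then the range has a short description. The subspace $W$ in its hypothesis is not known to the procedure.

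**Lemma 4.2 (Key Lemma).** *There is an absolute constant $c$ with the following property. Let $Y$ be a described balanced polynomial from $V$ to $V$ of moderate size, with $Y(x)\succeq0$. Let $\lambda\le1$ be moderate, and let $D\ge1$. Suppose that some subspace $W$ of dimension at most $D$ satisfies*
$$\|W^\perp Y(x)\|\le\lambda/\log d,\qquad\|W^\perp\partial Y(x)\|\le\lambda/\log d .$$
*Then there is a described subspace $L$ with $\dim L\le N^cD$ and $\mathrm{rk}_\lambda(L^\perp Y(x)L^\perp)\le D/K^2$.*

### 4.2 A Perturbed Objective

Let $f(y)=\langle y^k|G|y^k\rangle$. We use levels $l=0,\dots,l_*$, where $l_*=\lceil\varepsilon^{-2}\rceil+1$. For each $l<l_*$, the procedure maintains a state $\sigma_l$ on $V^{\otimes s_l}$, which is initially maximally mixed. These states will always satisfy $\sigma_l\succeq\mu d^{-s_l}I$ for a moderate $\mu$, so that $\|\log\sigma_l\|\le2s_l\log d$. Define
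$$g_l(y)=f(y)+\sum_{i\le l}\theta_i\langle y^{s_i}|\log\sigma_i|y^{s_i}\rangle,\qquad g=g_{l_*-1}.$$

The parameters are chosen level by level, independently of the states. Put $n_*=2\log_2d+1$, $s_0=2$, and $\tau_0=\delta^2/(32k)$. Given $s_l$ and $\tau_l$, make the following choices in order.

1) Put $\tau_{l+1}=\big(\tau_l^2/(16n_*^2s_l^2\log d)\big)^2$ and $w_l=\tau_{l+1}/(10^6s_l^3\log d)$.

2) Choose $\theta_l>0$ small enough for (3) below, and put $\kappa_l=\theta_lw_l/32$.

3) Let $q_l$ and $P_l$ be given by Lemma 3.3 for $g_l$ and $\kappa_l$. Let $\bar q_l$ be the resulting bound on the size of $q_l$.

4) Let $s_{l+1}\ge s_l$ be an integer bounding the size of $JJ^\dagger$ whenever $J=\partial F\,(I\otimes P_l)$ and $F$ has size at most $4s_l$.

The requirements on the weights are
$$\sum_l\theta_ls_l\log d\le\frac\delta2,\qquad\|A_g(y)-A_{g_l}(y)\|\le\min\Big\{\kappa_l,\frac{\sqrt{\tau_{l+1}}}{32s_l^3\bar q_l}\Big\}\quad\text{for all }l<l_*.\tag{3}$$
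They can be met. Level $i$ contributes $O(\theta_is_i^3\log d)$ to $A_g$, and the last expression in (3) is fixed before any $\theta_i$ with $i>l$ is chosen. The number of levels depends only on $\varepsilon$, so all the parameters are moderate.

From now on, $x$ is a maximizer of the current $g$. Call a test $T$ on $V^{\otimes s_l}$ *improving* if the polynomial $a(y)=\langle y^{s_l}|T|y^{s_l}\rangle$ satisfies
$$\|\partial a(x)P_l(x)\|^2\ge w_l.$$

**Lemma 4.3.** *Given an improving test, one can update $\sigma_l$, using one guessed bit, so that $\max g$ increases by at least a fixed moderate amount.*

**Proof.** We omit the index $l$. Replacing $T$ by $-T$ if necessary, assume that $a(x)\ge\mathrm{tr}\,\sigma T$. Let $u$ be the unit vector parallel to $(\partial a(x)P(x))^\dagger$, and put $\varphi=Q_xP(x)u$. Then $\|\varphi\|\le2$ and $\partial a(x)\varphi\ge\sqrt w$. By Lemma 3.3 and (3), we also have $\langle\varphi|A_g(x)|\varphi\rangle\le8\kappa$.

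For a small $r>0$, put $\gamma=r\sqrt w$, and replace $\sigma$ by
$$(1-\mu)\,\sigma[\gamma T]+\mu d^{-s}I.$$
Evaluate the new objective at the normalization of $x+r\varphi$. By (1), (2), and monotonicity of the logarithm, its value exceeds the old $g(x)$ by at least
$$2\theta\gamma r\sqrt w-\theta\gamma^2-16\kappa r^2-Cr^3-2\theta\mu=\tfrac12\theta wr^2-Cr^3-2\theta\mu .$$
Here $C$ is moderate and independent of $\mu$. Choose first $r$ and then $\mu$ to be sufficiently small moderate numbers, common to all levels. $\square$

### 4.3 Descending through the Levels

Put $r_l=K^l/2$.

**Lemma 4.4.** *Let $F$ be a described Hermitian polynomial from $V$ to $V$ of size at most $s_l$. Then there is either a described improving test, at some level, or a described Hermitian matrix $\Lambda$ with*
$$\mathrm{rk}_{\tau_l}(F(x)-\Lambda)\le r_l .$$

**Proof.** We use downward induction on $l$. For $l=l_*$ we have $r_l\ge d$, so $\Lambda=0$ works. Let $l<l_*$, and abbreviate
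$$s=s_l,\quad\tau=\tau_l/n_*,\quad r=r_l/n_*,\quad\tau'=\tau_{l+1},\quad r'=r_{l+1}.$$
Whenever an improving test appears, we output it and stop.

First apply the induction hypothesis to $F$. The resulting matrix has at most $r'$ eigenvalues of modulus above $s+\tau'$. Replace those eigenvalues by zero, and call the result $\Lambda_0$. Then $F_0=F-\Lambda_0$ has size at most $4s$, and $\mathrm{rk}_{\tau'}F_0(x)\le2r'$.

We maintain a described subspace $L$, initially $V$, and write $F_L=LF_0L$, presented with exactly $s$ slots. While $\dim L>N^{c+1}r'$, we shrink $L$ by the following three steps.

*Step 1: the derivative along flat directions.* Put $J=\partial F_L\,(I\otimes P_l)$, so that $\|J(x)\|\le8s^2$. Suppose that $\|J(x)\|_2^2\ge\tau'\dim L/8$. Apply Lemma 3.5 to $\hat F_L$, with
$$\mathcal X=L,\qquad D=16s^2\dim L,\qquad\Phi(T)=\partial a(x)P_l(x),$$
where $a$ is the polynomial presented by $T$. We have $\sum_a\|\Phi(Z_a)\|^2=\|J(x)\|_2^2$, so we obtain an improving test.

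Otherwise, apply the induction hypothesis to $JJ^\dagger$, and compress the resulting matrix to $L$. Let $L_0\subseteq L$ be its spectral subspace above $2\tau'$, and put $L_1=L-L_0$. Weyl's inequalities give
$$\dim L_0\le\dim L/8+r',\qquad\mathrm{rk}_{\sqrt{3\tau'}}(L_1J(x))\le r' .$$
We also have $\mathrm{rk}_{\tau'}(L_1F_L(x))\le2r'$. Hence there is a subspace $W$ of dimension at most $3r'$ with
$$\|W^\perp L_1J(x)\|\le\sqrt{3\tau'},\qquad\|W^\perp L_1F_L(x)\|\le\tau'.\tag{4}$$

*Step 2: removing the derivative in the other directions.* Define the balanced polynomials
$$Y_0=L_1F_L^2L_1,\qquad Y=Y_0-\partial Y_0\,(I\otimes q_lv_g).$$
Since $v_g(x)=0$, we have $Y(x)=Y_0(x)\succeq0$. For the same reason, at the point $x$,
$$\partial Y=\partial Y_0\,\big(I\otimes(I-q_lA_g)\big)=\partial Y_0\,(I\otimes P_l)-\partial Y_0\,\big(I\otimes q_l(A_g-A_{g_l})\big).$$
The last term has norm at most $\sqrt{\tau'}$, by (3) and $\|\partial Y_0(x)\|\le32s^3$. By the product rule, the first term is
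$$L_1J\,(F_LL_1\otimes I)+L_1F_LJ\,(L_1\otimes I).$$
Now (4) shows that $\|W^\perp Y(x)\|$ and $\|W^\perp\partial Y(x)\|$ are both at most $16s^2\sqrt{\tau'}=\tau^2/\log d$.

*Step 3: shrinking.* Apply Lemma 4.2 to $Y$ with $\lambda=\tau^2$ and $D=3r'$, noting that $D/K^2\le r$. Project the resulting subspace into $L_1$, and call its image $L_2$. Then $\dim L_2\le3N^cr'$, and $L_3=L_1-L_2$ satisfies $\mathrm{rk}_\tau(L_3F_L(x))\le r$.

Replace $L$ by $L'=L_0+L_2$, whose dimension is at most $\dim L/2$. Since $F_L-F_{L'}=L_3F_L+L'F_LL_3$, we have
$$\mathrm{rk}_{2\tau}(F_L(x)-F_{L'}(x))\le2r .$$

After at most $\log_2d$ rounds, we reach $\dim L\le N^{c+1}r'$. Lemma 3.6, with $\xi$ the state $x^{s}$, then gives a described $\Lambda_1$ with $\|F_L(x)-\Lambda_1\|_2^2\le\tau^2r$. The relative precision needed here is at least $N^{-c-2}$. It follows that $\mathrm{rk}_\tau(F_L(x)-\Lambda_1)\le r$. Summing the errors, we obtain
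$$\mathrm{rk}_{n_*\tau}(F(x)-\Lambda_0-\Lambda_1)\le n_*r,$$
as required.

Each call at level $l$ makes at most $n_*$ calls at level $l+1$. The total number of calls is therefore moderate, so the whole procedure is short, with an absolute exponent. $\square$

**Proof of Theorem 4.1.** Since $\log\sigma_l\preceq0$, we always have $g\le f$. Initially $\max g\ge\max f-\delta/2$, by (3).

Apply Lemma 4.4 at level $0$ to $F(y)=yy^\dagger$. If it gives an improving test, update the objective by Lemma 4.3 and repeat with the new maximizer $x$. This happens at most a moderate number of times.

We thus obtain a described $\Lambda$ with $\mathrm{rk}_{\tau_0}(xx^\dagger-\Lambda)\le1/2$, that is, $\|xx^\dagger-\Lambda\|\le\tau_0$. At this point $f(x)\ge g(x)\ge\max f-\delta/2$. A top eigenvector $z$ of $\Lambda$ satisfies $|\langle z|x\rangle|^2\ge1-2\tau_0$. Hence $|f(z)-f(x)|\le2\sqrt{2k\tau_0}=\delta/2$. $\square$

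### 4.4 Quantifiers over Quantum States

**Corollary 4.5.** *For every $\varepsilon>0$ there is $\beta>0$ such that, whenever $k\ell/\delta\le d^\beta$, each of the following values can be computed deterministically within $\delta$ in time $\exp(d^\varepsilon)$, up to a polynomial factor in the input length.*

1. *The maximum of $\langle a_1^\ell\otimes\dots\otimes a_k^\ell|M|a_1^\ell\otimes\dots\otimes a_k^\ell\rangle$ over unit vectors $a_i\in V$, for an effect $M$. The case $\ell=1$ is $h_k(M)$.*
2. *The value $\max_a\min_\rho\mathrm{tr}\,M(aa^\dagger\otimes\rho)$, for an effect $M$, where $a=a_1\otimes\dots\otimes a_k$ and $\rho$ ranges over states on $V$.*

**Proof.** (1) Write a unit vector of $\mathbb C^k\otimes V$ as $y=\sum_i\sqrt{p_i}\,|i\rangle\otimes a_i$. Take $O(k(\ell+\log(2k/\delta)))$ copies of $y$, and measure the index in each copy. If every index occurs at least $\ell$ times, apply $M$ to the first $\ell$ occurrences of each index. Otherwise reject.

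The acceptance probability is the objective at $(a_1,\dots,a_k)$ multiplied by the probability of seeing enough occurrences. For uniform $p$, the latter probability is at least $1-\delta/2$. Apply Theorem 4.1 to this measurement, with error $\delta/2$.

(2) Let $m(a)$ denote the inner minimum. It suffices to distinguish $\max m\ge c_0+\delta/4$ from $\max m\le c_0$, for each $c_0$ on a grid.

Choose a large $u$ and $j=O(\delta^{-2}\log u)$ such that $3^u\ge400d^j$. Both can be taken polynomial in $\delta^{-1}\log d$. Take $j$ registers for $\rho$. In one *round*, apply $M$ to each register together with a fresh copy of $a$, and pass if the acceptance frequency is at most $c_0+\delta/8$. By Hoeffding's inequality, the following hold.

- If $m(a)\ge c_0+\delta/4$, a round passes with probability at most $1/3$ on every state of the registers.
- If $m(a)\le c_0$, a round passes with probability at least $1-u^{-5}$ on some pure state $w$ of the registers.

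Run $u$ rounds on the same registers, implementing each round by the square root of its effect. Let $\Gamma$ be the effect that all rounds pass. In the first case, its probability is at most $3^{-u}$. In the second case, its probability on $w$ is at least $0.99$, by gentle measurement.

Let $\Gamma'$ be the partial trace of $\Gamma$ over the registers, and put $\Pi=\{\Gamma'\ge1/4\}$. Let $\pi$ be the probability of $\Pi$ on the copies of $a$. In the first case, $\pi\le4d^j3^{-u}\le0.01$. In the second case, $\langle w|\Gamma|w\rangle\preceq\Gamma'$ gives $\sqrt{0.99}\le\sqrt\pi+1/2$, so $\pi\ge0.24$. Apply part (1) to $I-\Pi$. $\square$

By the minimax theorem, a prefix $\exists\rho_1\forall\rho_2\exists\rho_3$ over mixed states has the same value as $\exists\rho_1\exists\rho_3\forall\rho_2$ [GSS+22]. After purifying $\rho_1$ and $\rho_3$, it falls under part (2).

**Corollary 4.6.** *Suppose that a promise problem has a polynomial-time quantum verifier with $k(n)$ unentangled witnesses of $O(\log n)$ qubits and gap $\delta(n)$, where $k/\delta=n^{o(1)}$. Then it is in $\mathrm{BQTIME}(2^{n^\gamma})$ for every $\gamma>0$. If the verifier uses only $n^{o(1)}$ qubits, then it is in $\mathrm{DTIME}(2^{n^\gamma})$ for every $\gamma>0$.*

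**Proof.** Pad the witnesses so that $d=n^{\Theta(1)}$. The accepting operator has $d^{2k}=\exp(n^{o(1)})$ entries. Each entry can be estimated within $\delta d^{-k}/100$ by $\exp(n^{o(1)})$ quantum experiments. Under the second hypothesis, the entries can be computed classically in that time. Round the estimate to an effect, and apply Corollary 4.5. $\square$

The threshold $n^{o(1)}$ is sharp. Fix $\gamma>0$, and pad the instances in [ABD+09] and [BT12]. This gives NP-complete languages verified by $n^\gamma$ logarithmic witnesses with constant gap, or by two such witnesses with gap $n^{-\gamma}$.

## 5 Proof of the Key Lemma

We first treat one approximate eigenspace. Let $O$ be a described balanced polynomial from $V$ to $V$ of moderate size $s$, presented symmetrically with $s$ slots. In Sections 5.1 and 5.2, we assume that subspaces $U$ and $W$, with $R=\dim U\ge1$, satisfy
$$\dim W\le K^5R,\quad\|O(x)U\|\le\frac1K,\quad\|W^\perp(O(x)-I)\|\le\frac1{\log d},\quad\|W^\perp\partial O(x)\|\le\frac1{\log d}.\tag{5}$$

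### 5.1 A Local Estimate

Call a slot *excited* if it lies in $x^\perp$. Put $p=2800/(\varepsilon K)$. Let $\Pi_p$ be the projector on $V^{\otimes N}$ onto the states with at most $pN$ excited slots.

The next lemma says that, as long as few slots are excited, a vector nearly annihilated by $\hat O_N$ stays in a subspace not much larger than $U$.

**Lemma 5.1.** *There is a subspace $W'\supseteq U$ of dimension at most $K^6R$ with the following property. For every auxiliary space $\mathcal H$ and every unit vector $\Psi\in V\otimes V^{\otimes N}\otimes\mathcal H$,*
$$\|W'^\perp\Pi_p\Psi\|\le\|\hat O_N\Psi\|+o(K^{-1/2})+o(1)\,\|U^\perp\Psi\| .$$

**Proof.** Define $B:V\to V\otimes x^\perp$ by
$$Bu=(I\otimes Q_x\otimes\langle x^{s-1}|)\,\hat O\,(Uu\otimes x^s).$$
The partial trace $\Gamma=\mathrm{tr}_2BB^\dagger$ over the second factor has trace at most $s^2R$. Let $W'$ be the span of $U$, $W$, and $\{\Gamma>1/K\}$. Its dimension is at most $K^6R$.

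Write $\Pi=\Pi_p$, $\Pi'=\Pi_{2p}$, and $\Delta=\hat O_N-O(x)\otimes I$. The operator $\hat O_N$ changes the number of excited slots by at most $s\le pN$. Hence
$$W'^\perp\Pi\Psi=W'^\perp\Pi\hat O_N\Psi-W'^\perp(O(x)-I)\Pi\Psi-W'^\perp\Pi\Delta\Pi'\Psi .$$
Split $\Psi$ as $U\Psi+U^\perp\Psi$. By (5), the middle term has norm at most $1/K+\|U^\perp\Psi\|/\log d$. It remains to prove that
$$\|\Pi\Delta\Pi'\|=o(1),\qquad\|W'^\perp\Pi\Delta\Pi'U\|=o(\sqrt p).\tag{6}$$

Let $Z$ be an operator on $V\otimes V^{\otimes s}$, and let $Z_N$ be its average over tuples of slots. Suppose that $Z$ is supported on inputs with at least $j$ excited slots and on outputs with at least $i$ excited slots. If at most $2pN$ slots are excited, a random $s$-tuple contains $j$ of them with probability at most $(2sp)^j$. The Cauchy–Schwarz inequality therefore gives
$$\|\Pi'Z_N\Pi'\|\le\|Z\|\,(2sp)^{(i+j)/2}.\tag{7}$$

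Let $E_0,E_1,E_2$ project onto the states of $s$ slots with no, exactly one, and at least two excited slots, respectively. Then
$$\hat O-O(x)\otimes I=E_0\hat OE_1+E_1\hat OE_0+E_0\hat OE_2+E_2\hat OE_0+E_0^\perp(\hat O-O(x)\otimes I)E_0^\perp .$$
Applying (7) to each term gives the first bound in (6). It also shows that the last three terms contribute only $O(s^2p)=o(\sqrt p)$ to the second bound.

For the first term, symmetry of $\hat O$ gives $\|W^\perp E_0\hat OE_1\|=\|W^\perp\partial O(x)\|/\sqrt s$. By (5) and (7), it contributes at most $\sqrt{2p}/\log d$.

Only the second term remains. Put $C=(W'^\perp\otimes I)B$. Let $C_j$ act as $u\otimes x\mapsto Cu$ on $V$ and slot $j$, and as zero when that slot is excited. The operator $W'^\perp E_1\hat OE_0U$ differs from $\sum_{j\le s}C_j$ by an operator of norm at most $s^2$ to which (7) applies with $i=j=1$. So we need only show that
$$\frac sN\Big\|\Pi\sum_{j\le N}C_j\Big\|=o(\sqrt p).\tag{8}$$

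Put $n=\lfloor pN\rfloor\ge\sqrt N$ and $M_j=C_jC_j^\dagger$, and let $\bar M=\frac1n\sum_{j\le n}M_j$. Decompose a vector as $\sum_X\Psi_X$ according to the set $X$ of excited slots. The $X$-component of its image is $\sum_{j\in X}C_j\Psi_{X\setminus j}$. For $|X|\le n$, this has squared norm at most $n\|\bar M\|\sum_{j\in X}\|\Psi_{X\setminus j}\|^2$. Each component of $\Psi$ occurs for at most $N$ sets $X$. Thus the left side of (8) is at most $s\sqrt{p\|\bar M\|}$.

We have $0\preceq M_j\preceq s^2I$, and the partial trace of $M_j$ over slot $j$ is at most $I/K$. Put $a=\lceil2/\varepsilon^2\rceil$, so that $d\le K^{a/2}$. Tracing out one slot at a time gives
$$\|M_1\cdots M_a\|^2\le\mathrm{tr}(M_a\cdots M_2M_1^2M_2\cdots M_a)\le d\,(s^2/K)^a\le(sK^{-1/4})^{2a}.$$
In the expansion of $\bar M^a$, the fraction of products with a repeated index is at most $a^2/n$. Therefore
$$\|\bar M\|\le s^2(a^2/n)^{1/a}+sK^{-1/4}.$$
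Since $n^{-1/a}\le d^{-\varepsilon^3/6}$ and $s$ is moderate, we get $s^2\|\bar M\|=o(1)$. This proves (8). $\square$

### 5.2 Describing a Subspace That Can Be Copied

**Lemma 5.2.** *Under (5), there is a described subspace $L$ with $\dim L\le N^{O(1)}R$ and $\mathrm{tr}(LU)\ge R/N^{O(1)}$.*

**Proof.** We learn a state that consists of copies of a random vector in $U$ and copies of $x$. We then use its recovery map to produce more copies of the random vector. Lemma 5.1 confines the output to a small space. This bounds a conditional entropy, and the bound yields $L$.

*Step 1: the true state and the learned state.* Put
$$m=N^{16},\qquad\mathcal X=V\otimes\mathbb C^m,\qquad U'=U\otimes\mathbb C^m,\qquad R'=Rm.$$
Then $\dim\mathcal X\le d^2$. We call copies of $\mathcal X$ *labels*, and the accompanying copies of $V$ *probes*. Operators on $V$ act on labels through the first factor.

For a Haar-random unit vector $u\in U'$, let $\xi_j=\mathbb E\,(uu^\dagger)^{\otimes j}$. This is the maximally mixed state on $\mathrm{Sym}^j(U')$, a space of dimension $D_j=\binom{R'+j-1}{j}$.

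Put $t_0=N^4$ and $t_{i+1}=\lceil(1+1/K)t_i\rceil$. Stop at the first $t_I\ge N^5$. Then $t_I\le2N^5$ and $I\ge\frac K2\log N$. The *true state* is
$$\xi=\xi_{t_I+1}\otimes(xx^\dagger)^{\otimes(N+1)}.$$

Let $\sigma$ be a state on $\mathrm{Sym}^{t_I+1}(\mathcal X)\otimes\mathrm{Sym}^{N+1}(V)$. Obtain $\omega$ from $\sigma$ by depolarizing every label and probe independently with probability $\nu=N^{-12}$. With $\alpha=N^{-6}$, we have $\|\omega-\sigma\|_1\le\alpha$. The state $\omega$ is invariant under permutations of the labels and under permutations of the probes. Write $\omega_{j,n}$ for its marginal on $j$ labels and $n$ probes, and put $\omega_j=\omega_{j,0}$.

Every operator $\Theta$ whose expectations we compare below is computed from $\omega$, $\hat O$, and guessed integers. None depends otherwise on $x$, $U$, or $W$. Apply Lemma 3.4 to these operators, normalized and compressed to the symmetric subspaces. We obtain a described $\omega$ for which all of them satisfy
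$$|\mathrm{tr}\,\Theta(\omega-\xi)|\le2\alpha\|\Theta\|.\tag{9}$$

*Step 2: a channel that adds labels.* For each $i<I$, let $E$ consist of $t_i$ labels and $N$ probes, and let $B$ consist of $t_{i+1}-t_i$ further labels. Let $A$ be one more label and $A'$ one more probe.

The sum over $i$ of $I(A:B|E)_\omega+I(A':B|E)_\omega$ telescopes and is at most $6\log d$. Fix an $i$ for which this term is at most $12/(\varepsilon K)$, and write $t=t_i$ and $t'=t_{i+1}$. Let $\mathcal R$ be the channel of Fact 2.1, and put
$$\rho=\mathcal R\big(\xi_t\otimes(xx^\dagger)^{\otimes N}\big).$$
Since $\mathcal R(\omega_{t,N})=\omega_{t',N}$, applying (9) to both $\Theta$ and $\mathcal R^\dagger(\Theta)$ gives
$$\big|\mathrm{tr}\,\Theta\rho-\mathrm{tr}\,\Theta\big(\xi_{t'}\otimes(xx^\dagger)^{\otimes N}\big)\big|\le4\alpha\|\Theta\|.\tag{10}$$

Consider the effect that projects $A$ and a randomly chosen label of $EB$ onto their antisymmetric subspace. Its probability in $\omega$ is at most $\alpha$. Let $\pi$ be its probability in $\mathcal R(\omega_{AE})$. Fact 2.1 and monotonicity of fidelity give
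$$1-6/(\varepsilon K)\le\sqrt\alpha+\sqrt{1-\pi},$$
so $\pi\le13/(\varepsilon K)$. By (9), the probability is at most $14/(\varepsilon K)$ when $\mathcal R$ acts on the true state.

In the true state, conditional on $u$, the untouched label $A$ is the pure state $u\in U'$. The last probability is therefore half the probability that a random output label is orthogonal to $u$. Hence the expected fraction of labels of $\rho$ outside $U'$ is at most $28/(\varepsilon K)=p/100$. The same argument with $A'$ bounds the expected fraction of excited probes by $p/100$.

*Step 3: the output lies in a small space.* Let $\Theta$ be the average of $\hat O_N^\dagger\hat O_N$ over the $t'$ labels, with the probes serving as slots. By (5) and Lemma 3.2, its expectation in the true state is at most $(1/K+s^2/\sqrt N)^2\le4/K^2$. By (10), $\mathrm{tr}\,\Theta\rho\le5/K^2$.

Now measure, in $\rho$, three commuting observables: the number of excited probes, the number of labels outside $U'$, and the number of labels outside $W'\otimes\mathbb C^m$. Apply Lemma 5.1 to a purification of $\rho$ and to each label, then square and average. On the event that at most $pN$ probes are excited, this shows that the fraction of labels outside $W'\otimes\mathbb C^m$ contributes only $o(1/K)$ to its expectation.

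Let $\mathcal W\subseteq\mathrm{Sym}^{t'}(\mathcal X)$ be the subspace in which at most $pt'$ labels lie outside $U'$ and at most $\varepsilon t'/K$ labels lie outside $W'\otimes\mathbb C^m$. By (10), the labels of $\rho$ are symmetric with probability at least $1-4\alpha$. Three applications of Markov's inequality now give
$$\mathrm{tr}\,\mathcal W\rho\ge0.96.\tag{11}$$

To bound $\dim\mathcal W$, we use $t'\le R'$, the inequality $D_{t'-j}\le D_{t'}(t'/R')^j$, and $\dim\mathrm{Sym}^j(\mathbb C^D)\le(D+j)^j/j!$. These give
$$\dim\mathcal W\le D_{t'}\sum_{j\le pt'}\frac{(2K^6t')^j}{j!}\sum_{j\le\varepsilon t'/K}\frac{(2dt')^j}{j!}\le D_{t'}\Big(\frac{2eK^6}p\Big)^{pt'}\Big(\frac{2edK}\varepsilon\Big)^{\varepsilon t'/K}.$$
Moreover, $D_{t'}/D_t\le R'^{\,t'-t}$, $t'/K\le2(t'-t)$, and $\log K\le2\varepsilon^2\log d$. The last two factors above therefore contribute $O(\varepsilon\log d)(t'-t)$ to the logarithm. Hence
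$$\log(\dim\mathcal W/D_t)\le(t'-t)\big(\log R'+O(\log N)\big).\tag{12}$$

*Step 4: an entropy bound.* For $j\in\{t,t'\}$, put $H_j=-\log\omega_j$ and $h_j=\mathrm{tr}\,\xi_jH_j$. We first show that $H_j$ is concentrated in the state $\xi_j$.

Because of the depolarizing noise, $\|H_j\|\le3j\log d$, and for each label $i$,
$$\nu d^{-2}\,(\mathrm{tr}_i\omega_j)\otimes I\preceq\omega_j\preceq d^2\,(\mathrm{tr}_i\omega_j)\otimes I .$$
Thus $H_j$ is within $3\log d$ of an operator acting trivially on label $i$. Its variance in a product state $u^j$ is consequently at most
$$\sum_i\|(I-uu^\dagger)_iH_ju^j\|^2\le9j\log^2d .$$
The mean $\langle u^j|H_j|u^j\rangle$ is $(6j^2\log d)$-Lipschitz in $u$. Since $R'\ge N^{16}$, its variance over $u$ is also at most $9j\log^2d$. By Chebyshev's inequality, for some $\eta=O(\sqrt{t'}\log d)$, the projectors
$$\Pi_1=\{H_t\le h_t+\eta\},\qquad\Pi_2=\{H_{t'}\ge h_{t'}-\eta\}$$
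have probability at least $1-10^{-4}$ in $\xi_t$ and $\xi_{t'}$, respectively. We may take their thresholds to be integers.

We have $\Pi_1\xi_t\Pi_1\preceq e^{h_t+\eta}\omega_t/D_t$. The noise on the probes gives $\omega_t\otimes I\preceq(d/\nu)^N\omega_{t,N}$. Applying $\mathcal R$, we obtain
$$\rho':=\mathcal R\big(\Pi_1\xi_t\Pi_1\otimes(xx^\dagger)^{\otimes N}\big)\preceq\frac{(d/\nu)^Ne^{h_t+\eta}}{D_t}\,\omega_{t',N}.$$

Next, $\|\rho-\rho'\|_1\le0.02$. By (10), also $\|\rho-\Pi_2\rho\Pi_2\|_1\le0.03$. Together with (11), this gives
$$0.9\le\mathrm{tr}(\Pi_2\mathcal W\Pi_2\,\rho')\le\frac{(d/\nu)^Ne^{h_t+\eta}}{D_t}\;e^{-h_{t'}+\eta}\dim\mathcal W .$$
Both $\eta$ and $N\log(d/\nu)$ are $o(t'-t)$. By (9), $|h_j-S(\omega_j)|\le1$. Taking logarithms and using (12), we obtain
$$S(\omega_{t'})-S(\omega_t)\le(t'-t)\big(\log R'+O(\log N)\big).$$
Hence some $j$ with $t\le j<t'$ satisfies
$$S(\omega_{j+1})-S(\omega_j)\le\log R'+O(\log N).\tag{13}$$

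*Step 5: extracting a subspace.* Regard $\omega_{j+1}$ as a state on $\mathcal X\otimes\mathcal E$, where $\mathcal E=\mathcal X^{\otimes j}$. Round the eigenvalues of $\omega_j$ up to integer powers of $e$, obtaining $\tilde\omega$. This operator has at most $N^6$ distinct eigenvalues.

Pinch $\omega_{j+1}$ by the eigenprojectors of $I\otimes\tilde\omega$, obtaining $\omega'$. This increases the entropy by at most $6\log N$ and preserves the marginal $\omega_j$. The operators $\omega'$ and $I\otimes\tilde\omega$ commute. Put
$$Z=\log(I\otimes\tilde\omega)-\log\omega',\qquad z=S(\omega_{j+1})-S(\omega_j)+6\log N+2,\qquad\hat F=\{Z\le z\}.$$

We have $Z\succeq-2\log d$, and the mean of $Z$ in $\omega'$ is at most $z-1$. Markov's inequality gives $\mathrm{tr}\,\hat F\omega'\ge1/N$. Since $\hat F$ is invariant under the pinching, also $\mathrm{tr}\,\hat F\omega_{j+1}\ge1/N$.

On the other hand, $\hat F\preceq e^z\,\tilde\omega^{-1/2}\omega'\tilde\omega^{-1/2}$. By (13),
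$$\|\mathrm{tr}_{\mathcal X}\hat F^2\|=\|\mathrm{tr}_{\mathcal X}\hat F\|\le e^z\le R'N^{O(1)}.$$

By (9), $\mathrm{tr}\,\hat F\xi_{j+1}\ge1/(2N)$. We have $\xi_{j+1}\preceq(j+1)\,\xi_1\otimes\xi_j$, because $D_1D_j/D_{j+1}\le j+1$. In the notation of Lemma 3.6, it follows that
$$\mathrm{tr}(F[\xi_j]\,U')\ge R'N^{-7}.$$
That lemma gives a described state $\sigma'$ with $\|F[\sigma']-F[\xi_j]\|_2^2\le R'N^{-14}/4$.

Put $\Gamma=\frac1m\mathrm{tr}_{\mathbb C^m}F[\sigma']$. By Cauchy–Schwarz and the preceding bounds,
$$0\preceq\Gamma\preceq I,\qquad\mathrm{tr}\,\Gamma\le RN^{O(1)},\qquad\mathrm{tr}(\Gamma U)\ge RN^{-7}/2 .$$
The subspace $L=\{\Gamma>N^{-7}/4\}$ has dimension at most $RN^{O(1)}$ and satisfies $\mathrm{tr}(LU)\ge RN^{-7}/4$. $\square$

### 5.3 Completing the Proof

**Proof of Lemma 4.2.** Let $s$ be the size of $Y$, and let $c_1$ be an absolute constant bounding both exponents in Lemma 5.2. We enlarge a described subspace $L$, starting from zero.

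Put $Y_L=L^\perp YL^\perp$ and $Z=Y_L(x)$. The hypotheses of the lemma hold for $Y_L$, with $W$ replaced by its image under $L^\perp$. In particular, $Z$ has at most $D$ eigenvalues above $\lambda/2$.

Suppose that $\mathrm{rk}_\lambda Z>D/K^2$. Divide $[\lambda,s]$ into intervals of length $K^{-2}$. Some interval $[\lambda_*,\lambda_*+K^{-2}]$ has a nonzero spectral subspace $U$ of dimension $R\ge D/K^5$. Guess $\lambda_*$. Then $O=I-Y_L/\lambda_*$ satisfies (5). Lemma 5.2 gives a described subspace $L_+$ with
$$\dim L_+\le N^{c_1}R,\qquad\mathrm{tr}(L_+U)\ge RN^{-c_1}.$$
Projecting $L_+$ into $L^\perp$ preserves both bounds. We do so, and replace $L$ by $L+L_+$.

To count the repetitions, consider
$$\Phi(Z)=\mathrm{tr}\,(Z-\lambda/2)_+^2.$$
This is the squared Hilbert–Schmidt distance from $Z$ to the set of Hermitian matrices bounded above by $\lambda/2$. It is monotone in $Z$, and initially it is at most $s^2D$.

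The new $Z$ has the same nonzero eigenvalues as $Z-\Delta$, where $\Delta=Z^{1/2}L_+Z^{1/2}\succeq0$. For $0\le a\le1$,
$$\Phi(Z-\Delta)\le\Phi(Z-a\Delta)\le\|(Z-\lambda/2)_+-a\Delta\|_2^2\le\Phi(Z)-a\lambda^2RN^{-c_1}+a^2s^2N^{c_1}R .$$
Take $a=N^{-2c_1-1}$. Then $\Phi$ drops by at least $RN^{-3c_1-2}$.

Since $D/K^5\le R\le D$, there are at most $N^{3c_1+3}$ repetitions, and the final $L$ has dimension at most $N^{4c_1+3}D$. When the process stops, $\mathrm{rk}_\lambda Z\le D/K^2$. This proves Lemma 4.2, and with it Theorem 4.1. $\square$

## 6 Future Challenges

### 6.1 Seeking a Quasi-Polynomial Bound

A running time of $\exp(\mathrm{polylog}\,d)$ would give $\mathrm{QMA}(2)\subseteq\mathrm{EXP}$. Our proof falls short of this in two places. Each level in Section 4.2 raises the size of the polynomials to a constant power. Also, the count in (12) loses a factor $K^{O(1/\varepsilon)}$ per added label. Both losses would have to be removed.

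### 6.2 Elimination of Quantifiers

Our descriptions depend on the whole matrix $G$. Suppose instead that $G$ depends polynomially on a free quantum variable. Can a nearly optimal witness be prepared from $d^{o(1)}$ copies of that variable? A positive answer would give a form of quantifier elimination for the first-order theories proposed in [Yam20], and it would be a route to extending Corollary 4.5 to any constant number of alternations.

## References

[Aar06] S. Aaronson. QMA/qpoly ⊆ PSPACE/poly: de-Merlinizing quantum protocols. CCC 2006.

[ABD+09] S. Aaronson, S. Beigi, A. Drucker, B. Fefferman, P. Shor. The power of unentanglement. *Theory of Computing* 5, 2009.

[ABI86] N. Alon, L. Babai, A. Itai. A fast and simple randomized parallel algorithm for the maximal independent set problem. *J. Algorithms* 7, 1986.

[ACH+18] S. Aaronson, X. Chen, E. Hazan, S. Kale, A. Nayak. Online learning of quantum states. NeurIPS 2018.

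[AHR26] P. Anderson, S. B. Hopkins, A. Rajaraman. A simple algorithm for best separable state. arXiv:2608.10147.

[BCY11] F. Brandão, M. Christandl, J. Yard. A quasipolynomial-time algorithm for the quantum separability problem. STOC 2011.

[BH13] F. Brandão, A. Harrow. Quantum de Finetti theorems under local measurements with applications. STOC 2013.

[BKS17] B. Barak, P. Kothari, D. Steurer. Quantum entanglement, sum of squares, and the log rank conjecture. STOC 2017.

[BT12] H. Blier, A. Tapp. A quantum characterization of NP. *Computational Complexity* 21, 2012.

[DMTL21] G. De Palma, M. Marvian, D. Trevisan, S. Lloyd. The quantum Wasserstein distance of order 1. *IEEE Trans. Inf. Theory* 67, 2021.

[FR15] O. Fawzi, R. Renner. Quantum conditional mutual information and approximate Markov chains. *Commun. Math. Phys.* 340, 2015.

[GSS+22] S. Gharibian, M. Santha, J. Sikora, A. Sundaram, J. Yirka. Quantum generalizations of the polynomial hierarchy with applications to QMA(2). *Computational Complexity* 31, 2022.

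[Hay02] M. Hayashi. Optimal sequence of quantum measurements in the sense of Stein's lemma in quantum hypothesis testing. *J. Phys. A* 35, 2002.

[HLM17] A. Harrow, C. Lin, A. Montanaro. Sequential measurements, disturbance and property testing. SODA 2017.

[HM13] A. Harrow, A. Montanaro. Testing product states, quantum Merlin–Arthur games and tensor optimization. *J. ACM* 60, 2013.

[JRS+18] M. Junge, R. Renner, D. Sutter, M. M. Wilde, A. Winter. Universal recovery maps and approximate sufficiency of quantum relative entropy. *Ann. Henri Poincaré* 19, 2018. arXiv:1509.07127.

[JWX26] F. G. Jeronimo, P. Wu, H. Xu. Optimal quantum de Finetti theorems via argmax rounding. arXiv:2608.02590.

[KMY03] H. Kobayashi, K. Matsumoto, T. Yamakami. Quantum Merlin–Arthur proof systems: are multiple Merlins more helpful to Arthur? ISAAC 2003.

[LW17] M. Lemm, M. M. Wilde. Information-theoretic limitations on approximate quantum cloning and broadcasting. *Phys. Rev. A* 96, 2017.

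[Mal26] G. Malavolta. Quantum separability in polynomial time. arXiv:2607.23773.

[Tro16] J. A. Tropp. The expected norm of a sum of independent random matrices: an elementary approach. In *High Dimensional Probability VII*, 2016.

[TRW05] K. Tsuda, G. Rätsch, M. K. Warmuth. Matrix exponentiated gradient updates for on-line learning and Bregman projection. *J. Mach. Learn. Res.* 6, 2005.

[Yam02] T. Yamakami. Quantum NP and a quantum hierarchy. IFIP TCS 2002.

[Yam20] T. Yamakami. A schematic definition of quantum polynomial time computability. *J. Symbolic Logic* 85, 2020.
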